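\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=3.2cm,right=3.2cm,bottom=4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{A logarithmically enhanced area law for ground states of the Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the attractive Hubbard model on the $d$-dimensional
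torus of side $L$. For every dimension and coupling, and for all chemical
potentials outside a set of measure $\varepsilon$, the entanglement entropy of
every box $B$ is shown to be at most $C_d\,\varepsilon^{-1/2}|\partial B|\ln L$.
This is the order attained by the free Fermi gas. The same bound holds for the
half-filled repulsive model, with a magnetic field in place of the chemical
potential. Both results follow from an inequality valid on any finite graph and in
any external potential. Neither a spectral gap nor a bound on the density of states
is assumed. The proof follows the ground state as a pairing field is switched on and
bounds the resulting change of entropy by the compressibility.
\end{abstract}

\section{Introduction}

A system of spin-$\frac12$ fermions on a finite set $\Lambda$ is described by
operators $c_{x\sigma}$, $x\in\Lambda$, $\sigma\in\{\up,\dn\}$, which obey the
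canonical anticommutation relations on Fock space. Those with $x$ in a region
$A\subset\Lambda$ generate an algebra of $4^{|A|}\times4^{|A|}$ matrices. A
normalized vector $\psi$ of definite fermion parity induces a density matrix
$\varrho_A$ on this algebra, and the entanglement entropy (EE) of the region is
\begin{equation}
 S(\psi,A):=-\tr\varrho_A\ln\varrho_A .
\end{equation}
It is the same for $A$ and $A^c$, and it is at most $|A|\ln4$.

Ground states of local Hamiltonians often have much less entropy. For spin systems
with a unique gapped ground state, the EE is bounded by a multiple of the surface
area $|\partial A|$ in one dimension~\cite{Has} and, by a recent result, in
two~\cite{OAI}. Without a gap this area law may fail. For free fermions with a Fermi
surface, the EE of a region of linear size $L$ is of order $L^{d-1}\ln L$, with a
coefficient given by Widom's formula~\cite{Wolf,GK,LSS}. Specially designed gapless
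chains violate the area law even by a power of $L$~\cite{VRL,MS}.

For the standard models of interacting fermions, the violation is expected to be no
worse than in the free gas. This is supported by bosonization and scaling
arguments~\cite{Swi,DSY,SS,SM}. Rigorous bounds for gapless interacting systems are
available under hypotheses on the low-energy density of states or the heat
capacity~\cite{Mas,BC,GA}. Such hypotheses are hard to verify. Moreover, when the
heat capacity vanishes as a power of the temperature, the resulting bounds exceed the
area by a power of $L$. We know of no earlier bound of order $L^{d-1}\ln L$ for
gapless Hubbard ground states at a fixed non-zero coupling. Here we prove one for the
attractive model, at all couplings and most chemical potentials.

\subsection{The Hubbard model and its ground states}

Let $(\Lambda,\mathcal E)$ be a simple graph with $n=|\Lambda|\geqslant2$ vertices,
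and let $\partial A$ be the set of edges with exactly one endpoint in $A$. We write
$N_{x\sigma}=c_{x\sigma}^*c_{x\sigma}$, $N_\sigma=\sum_xN_{x\sigma}$ and
$N=N_\up+N_\dn$. The attractive Hubbard Hamiltonian at chemical potential $\mu\in\R$
is
\begin{align}
 H_\mu&=T+\sum_{x\in\Lambda}\Big[(v_x-\mu)(N_{x\up}+N_{x\dn}-1)
   -U_x\big(N_{x\up}-\tfrac12\big)\big(N_{x\dn}-\tfrac12\big)\Big],\label{eq:H}\\
 T&=-\sum_{\{x,y\}\in\mathcal E}\sum_\sigma t_{xy}
   \big(c_{x\sigma}^*c_{y\sigma}+c_{y\sigma}^*c_{x\sigma}\big).\notag
\end{align}
Throughout, the hopping amplitudes are real with $0<|t_{xy}|\leqslant1$, the
potentials $v_x\in\R$ are arbitrary, and $U_x\geqslant0$. By the \emph{homogeneous
model} we mean the torus $\Lambda=(\Z/L\Z)^d$, $L\geqslant3$, with nearest-neighbor
edges and $t_{xy}=1$, $v_x=0$, $U_x=U$.

We call $\mu$ \emph{regular} if the lowest eigenvalue of $H_\mu$ on Fock space is
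simple, and then denote the normalized ground state by $\psi_\mu$.

\begin{proposition}\label{prop:regular}
If $\mu$ is regular, then $N_\up\psi_\mu=N_\dn\psi_\mu$. If the graph is connected
and all $U_x>0$, or if all $U_x=0$, then all but finitely many $\mu$ are regular.
\end{proposition}

This is essentially due to Lieb~\cite{Lieb}; see Section~\ref{sec:two}. Two
instances of the homogeneous model help to place the results below.

\medskip\noindent\textbf{Free fermions.} Let $U=0$ and $|\mu|<2d$, and let $B$ be the
half torus $\{0\leqslant x_1<L/2\}$. A Fourier transform in the other coordinates
splits the system into $L^{d-1}$ rings. A positive fraction of them is partially
filled, and these contribute an entropy of order $\ln L$ each. Thus $S(\psi_\mu,B)$
is of order $|\partial B|\ln L$, cf.~\cite{Wolf,GK}.

\medskip\noindent\textbf{Repulsive model at half filling.} For even $L$, Shiba's
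transformation~\cite{Shiba}, $c_{x\dn}\mapsto(-1)^{x_1+\dots+x_d}c_{x\dn}^*$, maps
$H_\mu$ to
\begin{equation}\label{eq:rep}
 T+U\sum_{x\in\Lambda}\big(N_{x\up}-\tfrac12\big)\big(N_{x\dn}-\tfrac12\big)
 -\mu\,(N_\up-N_\dn).
\end{equation}
This is the repulsive Hubbard model in a magnetic field $\mu$. The relation
$N_\up=N_\dn$ becomes $N=n$, so its ground state is half filled. The transformation
preserves the algebra of each region and therefore all entropies.

\subsection{Main results}

A box is a product of $d$ non-empty intervals of $\Z/L\Z$. Its sides may be unequal,
and they may wrap around the torus.

\begin{theorem}\label{thm:torus}
For every $d\geqslant1$ there is $C_d\in(0,\infty)$ such that the homogeneous model
satisfies, for all $U\geqslant0$ and $L\geqslant3$,
\begin{align}
 \int_\R\ \max_{\text{boxes }B\neq\Lambda}
  \left(\frac{S(\psi_\mu,B)}{|\partial B|}\right)^{2}\dd\mu
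  &\leqslant C_d^2\,(\ln L)^2,\label{eq:boxes}\\
 \int_\R\ \max_{\emptyset\neq A\subsetneq\Lambda}
  \left(\frac{S(\psi_\mu,A)}{|\partial A|}\right)^{2}\dd\mu
  &\leqslant C_d^2\,(\ln L)^4.\label{eq:sets}
\end{align}
For even $L$, the same bounds hold for the ground state of~\eqref{eq:rep}.
\end{theorem}

\noindent Some comments on the scope of this statement are in order.
\begin{enumerate}
\item By Chebyshev's inequality, for every $\varepsilon>0$ there is a set of chemical
potentials of Lebesgue measure at most $\varepsilon$ outside which
\[
 S(\psi_\mu,B)\leqslant C_d\,\varepsilon^{-1/2}\,|\partial B|\ln L
\]
holds for all boxes simultaneously. The case $U=0$ shows that the order of the
right-hand side of~\eqref{eq:boxes} is optimal among bounds valid for all $U$.

\item At any fixed $U$, partial filling occurs on an interval of chemical potentials
which does not shrink with $L$. Indeed, comparison with a product of two-site ground
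states shows that for $2|\mu|<\sqrt{4+U^2/4}-U/2$ the density stays away from $0$ and
$2$ as $L\to\infty$.

\item The exceptional set depends on $L$ and $U$, and we do not show that it is
empty. In particular, the point $\mu=0$ is covered only conditionally, see the second
comment after Theorem~\ref{thm:graph}. The repulsive model away from half filling is
not covered. The logarithm is that of the system size, also for small boxes. For
$U>0$ and $d\geqslant2$ one expects a superconductor with a strict area law, and this
remains open.
\end{enumerate}

The estimate behind Theorem~\ref{thm:torus} uses neither translation invariance nor
the geometry of the lattice. Call two sets $A,A'\subset\Lambda$ \emph{separated} if,
possibly after replacing one or both by their complements, they are disjoint and no
edge joins them. A \emph{separated family} $\A$ is a collection of pairwise separated
sets with non-empty boundaries. An example is given by the sets
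$\{x_1\leqslant j\}$, $1\leqslant j<L$, in the cube $\{1,\dots,L\}^d\subset\Z^d$.

\begin{theorem}\label{thm:graph}
For every Hamiltonian of the form~\eqref{eq:H} there is a function
$f:\R\to[0,\infty]$ with $\|f\|_{L^2(\R)}\leqslant60\ln n$ such that
\begin{equation}\label{eq:graph}
 \sum_{A\in\A}\frac{S(\psi_\mu,A)^2}{|\partial A|}\leqslant n\,\big(7+f(\mu)\big)^2
\end{equation}
for all regular $\mu$ and all separated families $\A$.
\end{theorem}

\noindent We add three observations.
\begin{enumerate}
\item In the example of the cube, \eqref{eq:graph} bounds the EE by a multiple of
$L^{d-1}\ln L$ for most positions of the cut and most $\mu$. This holds in every
external potential, whether periodic, quasi-periodic or random.

\item The function $f$ is an explicit integral, given in~\eqref{eq:f}, of the square
root of the compressibility $\kappa(\mu,h)$ in a pairing field $h$. If
$\kappa(\mu,h)\leqslant\kappa_0$ for some given $\mu$ and all $h>0$, then
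$f(\mu)\leqslant42\sqrt{\kappa_0}\ln n$, and no average is needed.

\item In this generality exceptional chemical potentials do occur. The free chain
of~\cite{VRL}, whose hopping decreases rapidly away from the center, has extensive
entropy at $\mu=0$ across a positive fraction of its cuts.
\end{enumerate}

To prove Theorem~\ref{thm:graph} we connect $\psi_\mu$ to an almost unentangled state
by increasing the pairing field, and we integrate the derivative of the EE. For
gapped paths this strategy is due to Van Acoleyen, Mari\"en and
Verstraete~\cite{VMV}. Our path has no uniform gap. Instead, we show that the
entropies of separated sets have orthogonal gradients with respect to the excitation
energy. Bessel's inequality then bounds all their derivatives together by one inverse
spectral moment of the pairing operator. A correlation inequality and a commutator
identity bound this moment by the compressibility, whose integral over $\mu$ is at
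most~$2$.

\section{The model in a pairing field}

With $\Delta_x=c_{x\dn}c_{x\up}$ and $P=\sum_x\Delta_x$, we consider
\begin{equation}
 H_{\mu,h}:=H_\mu-hV,\qquad V:=P+P^*,\qquad h>0 .
\end{equation}

\subsection{Two-copy formulation}\label{sec:two}

Let $\F$ be the Fock space of spinless fermions on $\Lambda$. Its annihilation
operators $a_x$ are real matrices in the occupation basis. Put $M=\sum_xa_x^*a_x$. We
realize the spinful fermions on $\F\otimes\F$ by $c_{x\up}=a_x\otimes1$ and
$c_{x\dn}=(-1)^M\otimes a_x$. Conjugation with $(-1)^{M(M-1)/2}\otimes1$ leaves
$H_\mu$ unchanged and turns $\Delta_x$ into $b_x:=a_x\otimes a_x$. Up to an additive
constant, $H_{\mu,h}$ thereby becomes
\begin{equation}\label{eq:two}
 D\otimes1+1\otimes D-\sum_xU_x\,b_x^*b_x-h\sum_x(b_x+b_x^*),
\end{equation}
where $D=\sum_{x,y}D_{xy}a_x^*a_y$ with a real symmetric matrix $(D_{xy})$. The next
lemma is Lieb's spin-reflection argument~\cite{Lieb}, with the pairing field
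included.

\begin{lemma}\label{lem:unique}
For $h>0$, the lowest eigenvalue of $H_{\mu,h}$ is simple, and its normalized
eigenvector $\psi_{\mu,h}$ is annihilated by $N_\up-N_\dn$.
\end{lemma}

\begin{proof}
Identify $\F\otimes\F$ with the matrices on $\F$ through
$\xi\otimes\eta\mapsto\xi\eta^T$. Then~\eqref{eq:two} acts as
\[
 \mathcal H(X)=DX+XD-\sum_CCXC^*,
\]
where $C$ runs over $\sqrt{U_x}\,a_x^*a_x$, $\sqrt h\,a_x$ and $\sqrt h\,a_x^*$,
$x\in\Lambda$. Since $\mathcal H(X^*)=\mathcal H(X)^*$, the ground space is spanned
by Hermitian matrices. If $X$ is Hermitian with eigenvalues $\lambda_i$ and
orthonormal eigenvectors $e_i$, then
\[
 \tr X\mathcal H(X)=2\tr DX^2-\sum_C\sum_{i,j}\lambda_i\lambda_j\,
 |\langle e_i,Ce_j\rangle|^2 .
\]
Replacing $X$ by $|X|$ preserves the norm and does not increase this expression.
Hence the positive and negative parts of a Hermitian ground state lie in the ground
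space.

Let $X\geqslant0$ lie in the ground space and let $X\xi=0$. Then
$0=\langle\xi,\mathcal H(X)\xi\rangle=-\sum_C\langle C^*\xi,XC^*\xi\rangle$. Thus
$\ker X$ is invariant under all $a_x$ and $a_x^*$, and so $X=0$ or $X>0$. It follows
that every non-zero Hermitian ground state is definite. Two definite matrices cannot
be orthogonal, which proves simplicity.

Finally, $N_\up-N_\dn$ commutes with $H_{\mu,h}$ and acts as $X\mapsto[M,X]$. The
ground state $X>0$ therefore satisfies $[M,X]=mX$ for some $m$. Taking the trace
gives $m=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Any limit point of $\psi_{\mu,h}$ as $h\downarrow0$ is a ground state of $H_\mu$ with
$N_\up=N_\dn$. This proves the first claim. The lowest energies in the sectors of
fixed $N$ are affine functions of $\mu$ with distinct slopes. For all but finitely
many $\mu$ the ground space thus lies in one sector, whose particle number must be
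even. By~\cite[Theorem~1]{Lieb}, the ground state in a sector of even particle number
is unique if the hopping is real and connected and the interaction is strictly
attractive at every site. If all $U_x=0$, every $\mu$ outside the one-particle
spectrum is regular.
\end{proof}

\subsection{Correlation inequality and compressibility}

For fixed $\mu$ and $h>0$ we abbreviate $H=H_{\mu,h}$ and $\psi=\psi_{\mu,h}$. We
write $E$ for the ground-state energy and $\langle O\rangle=\langle\psi,O\psi\rangle$.

\begin{lemma}\label{lem:corr}
For all $x,y\in\Lambda$ and $t\geqslant0$, the two sides of the following inequality
are real, and
\begin{equation}\label{eq:corr}
 \big\langle\Delta_x\,e^{-t(H-E)}\Delta_y\big\rangle
 \leqslant\langle\Delta_x\rangle\langle\Delta_y\rangle .
\end{equation}
\end{lemma}

\begin{remark}
This is a consequence of a Lee--Yang property. A Lee--Yang theorem for the attractive
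Hubbard model in a pairing field was proven in~\cite{RMZT}. The time-integrated form
of~\eqref{eq:corr}, in the language of the half-filled repulsive model, is contained
in~\cite[Lemma~2.3]{MSe}, where it is derived from the stability of a sum of squared
free traces. We need the inequality at each time. Appendix~\ref{app} contains a
complete proof along the same lines.
\end{remark}

Let $R$ be the reduced resolvent, which equals $(H-E)^{-1}$ on $\psi^\perp$ and
vanishes on $\psi$. The inverse moments of an operator $O$ are
\[
 m_p(O):=\langle O\psi,R^pO\psi\rangle,\qquad p=1,2,3 .
\]
By Lemma~\ref{lem:unique}, the ground-state projection is real analytic in
$(\mu,h)\in\R\times(0,\infty)$. First-order perturbation theory expresses the
compressibility as
\begin{equation}
 \kappa(\mu,h):=\frac1n\,\partial_\mu\langle N\rangle=\frac2n\,m_1(N)\geqslant0 .
\end{equation}
Since $0\leqslant N\leqslant2n$, it obeys
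\begin{equation}\label{eq:sumrule}
 \int_\R\kappa(\mu,h)\dd\mu\leqslant2\qquad\text{for every }h>0 .
\end{equation}

\begin{lemma}\label{lem:moments}
For all $\mu\in\R$ and $h>0$,
\begin{equation}\label{eq:moments}
 m_3(V)\leqslant\frac{n\,\kappa}{8h^2},\qquad
 m_2(V)\leqslant\frac{n\sqrt\kappa}{4h^{3/2}} .
\end{equation}
\end{lemma}

\begin{proof}
Set $Y=P^*-P$ and $\Pi_t=e^{-t(H-E)}-|\psi\rangle\langle\psi|$.
Summing~\eqref{eq:corr} over $x$ and $y$ gives
\[
 \langle V\psi,\Pi_tV\psi\rangle-\langle Y\psi,\Pi_tY\psi\rangle
 =4\re\langle P^*\psi,\Pi_tP\psi\rangle\leqslant0 .
\]
As $R^p=\frac1{(p-1)!}\int_0^\infty t^{p-1}\Pi_t\dd t$, we conclude that
$m_p(V)\leqslant m_p(Y)$.

The moments of $Y$ are determined by the commutators $[H,N]=2hY$ and $[N,Y]=2V$. The
first gives $Y\psi=(2h)^{-1}(H-E)N\psi$. Hence
\begin{align*}
 m_3(Y)&=\frac{m_1(N)}{4h^2}=\frac{n\,\kappa}{8h^2},\\
 m_1(Y)&=\frac{\langle N(H-E)N\rangle}{4h^2}
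   =\frac{\langle[N,[H,N]]\rangle}{8h^2}
   =\frac{\langle V\rangle}{2h}\leqslant\frac n{2h},
\end{align*}
where we used $\|\Delta_x+\Delta_x^*\|=1$. The Cauchy--Schwarz inequality
$m_2(Y)^2\leqslant m_1(Y)\,m_3(Y)$ yields the second bound in~\eqref{eq:moments}.
\end{proof}

\section{Entanglement bounds on ground states}

\subsection{Bound on the derivative of the entropy}

We keep the notation of the last subsection. Given $A\subset\Lambda$, order the
fermionic modes so that those in $A$ come first. Fock space then factorizes as
$\mathcal K_A\otimes\mathcal K_{A^c}$. The algebra of $A$ acts on the first factor,
and the even part of the algebra of $A^c$ acts on the second. By
Lemma~\ref{lem:unique}, $\psi$ has even parity. Its two partial traces are therefore
even, and they coincide with $\varrho_A$ and $\varrho_{A^c}$.

Define $K_A=-\ln\varrho_A$ on the support of $\varrho_A$, and $K_A=0$ on its kernel.
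This is an even element of the algebra of $A$, so it commutes with the algebra of
$A^c$. The Schmidt decomposition $\psi=\sum_i\sqrt{p_i}\,e_i\otimes e_i'$, with
$p_i>0$, shows that
\begin{equation}\label{eq:mirror}
 K_A\psi=K_{A^c}\psi .
\end{equation}
Jensen's inequality for the concave function $s\mapsto\ln^2(e+s)$ on $[0,\infty)$
gives the rough bound
\begin{equation}\label{eq:rough}
 \|K_A\psi\|^2\leqslant\sum_ip_i\ln^2(e+p_i^{-1})\leqslant\ln^2(e+4^n)\leqslant4n^2 .
\end{equation}
The energy of $K_A\psi$ comes from the boundary of $A$ alone.

\begin{lemma}\label{lem:energy}
For $A,A'\subset\Lambda$ we have:
\begin{enumerate}[label=(\roman*)]
\item $\langle K_A\psi,(H-E)K_A\psi\rangle\leqslant16\,|\partial A|$.
\item $\re\langle K_A\psi,(H-E)K_{A'}\psi\rangle=0$ if $A$ and $A'$ are separated.
\end{enumerate}
\end{lemma}

\begin{remark}
This is an infinitesimal counterpart of the energy estimates for powers of reduced
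states, on one region and on nested regions, in~\cite[Section~3]{OAI}. The estimate
by row and column sums in the proof of (i) also appears there. In~\cite{OAI} these
estimates are combined with a spectral gap, as is the earlier bound of~\cite{AHS} on
the width of the entanglement spectrum.
\end{remark}

\begin{proof}
Since $(H-E)\psi=0$, we have
\begin{equation}\label{eq:double}
 2\re\langle K_A\psi,(H-E)K_{A'}\psi\rangle=\big\langle[K_A,[H,K_{A'}]]\big\rangle .
\end{equation}
The Hamiltonian is a sum of even terms $g$, each supported on a vertex or an edge.

For (ii) we may assume, by~\eqref{eq:mirror}, that $A$ and $A'$ are disjoint and not
joined by an edge. If the support of $g$ misses $A'$, then $[g,K_{A'}]=0$. Otherwise
it misses $A$. In that case $[g,K_{A'}]$ belongs to the algebra of $A^c$ and commutes
with $K_A$. Thus~\eqref{eq:double} vanishes.

For (i) take $A'=A$. Terms supported in $A^c$ commute with $K_A$. A term supported in
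$A$ contributes $\tr\varrho_A[K_A,[g,K_A]]$, which is zero because
$[\varrho_A,K_A]=0$. There remain the $4|\partial A|$ monomials
$-t_{xy}c_{x\sigma}^*c_{y\sigma}$ which cross the boundary. Each has the form
$O\otimes O'$ with $\|O\|,\|O'\|\leqslant1$. Its contribution to~\eqref{eq:double} is
\[
 -\sum_{i,j}\sqrt{p_ip_j}\,\ln^2(p_i/p_j)\,O_{ij}O'_{ij},
\]
where $O_{ij}=\langle e_i,Oe_j\rangle$ and $O'_{ij}=\langle e_i',O'e_j'\rangle$. The
inequality $\cosh(u/2)\geqslant u^2/8$ implies
$\sqrt{p_ip_j}\ln^2(p_i/p_j)\leqslant4(p_i+p_j)$. By the Cauchy--Schwarz inequality,
all row and column sums of the matrix $(|O_{ij}O'_{ij}|)$ are at most $1$. Each
monomial thus contributes at most $8$ in absolute value, and (i) follows.
\end{proof}

For a separated family $\A$ and a function $s:\A\to\R$, we introduce the norm
\[
 \|s\|_\A:=\Big(\sum_{A\in\A}\frac{s(A)^2}{|\partial A|}\Big)^{1/2}.
\]
Separated sets have disjoint boundaries. Hence $\A$ has at most
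$|\mathcal E|\leqslant n^2/2$ members, and
\begin{equation}\label{eq:crude}
 \|s\|_\A\leqslant n\max_{A\in\A}|s(A)| .
\end{equation}

\begin{lemma}\label{lem:derivative}
For fixed $\mu$, the entropies $S_h(A):=S(\psi_{\mu,h},A)$ are continuously
differentiable in $h>0$. For every separated family $\A$,
\begin{equation}\label{eq:derivative}
 \|\partial_hS_h\|_\A\leqslant\sqrt n\,
 \min\left\{\frac{3\sqrt\kappa}{h},\ \frac{n^2(1+\sqrt\kappa)}{h^{3/4}}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
With a suitable choice of phase, $\partial_h\psi=RV\psi$. The Hermitian matrix
$\varrho_A$ is real analytic in $h$. By Rellich's
theorem~\cite[Chapter~II, \S6]{Kato}, its eigenvalues $p_i(h)$ and orthonormal
eigenvectors can be chosen analytic as well. Being non-negative, each $p_i$ either
vanishes identically or has only zeros of order at least two. Hence $p_i\ln p_i$ is
continuously differentiable, and both its derivative and that of $p_i$ vanish at the
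zeros of $p_i$. Since $\sum_i\partial_hp_i=0$, we obtain
\begin{equation}\label{eq:firstlaw}
 \partial_hS_h(A)=\tr\big(K_A\,\partial_h\varrho_A\big)
 =2\re\langle K_A\psi,RV\psi\rangle .
\end{equation}

Write the right-hand side as $2\re\langle u_A,R^{3/2}V\psi\rangle$ with
$u_A=(H-E)^{1/2}K_A\psi$. By Lemma~\ref{lem:energy}, the vectors $u_A$, $A\in\A$, are
orthogonal for the real inner product $\re\langle\cdot,\cdot\rangle$, and
$\|u_A\|^2\leqslant16|\partial A|$. Bessel's inequality and Lemma~\ref{lem:moments}
give
\[
 \|\partial_hS_h\|_\A^2\leqslant64\,\|R^{3/2}V\psi\|^2=64\,m_3(V)
 \leqslant\frac{8n\kappa}{h^2}.
\]
This proves the first bound. For the second, we combine~\eqref{eq:firstlaw}
with~\eqref{eq:rough} and Lemma~\ref{lem:moments}:
\[
 |\partial_hS_h(A)|\leqslant4n\sqrt{m_2(V)}\leqslant2n^{3/2}\kappa^{1/4}h^{-3/4}.
\]
The claim follows from~\eqref{eq:crude} and $2\kappa^{1/4}\leqslant1+\sqrt\kappa$.
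\end{proof}

\subsection{Entropy bound on general graphs}

The integration of~\eqref{eq:derivative} starts from a field so large that hopping is
negligible.

\begin{lemma}\label{lem:large}
For all $\mu\in\R$, $h>0$ and $A\subset\Lambda$, we have
$S_h(A)\leqslant3\sqrt{n^3/h}$.
\end{lemma}

\begin{proof}
Write $H=T+\sum_xg_x$, where $g_x$ collects the terms at $x$. On the even subspace of
the site, $g_x$ has the eigenvalues $-U_x/4\pm\sqrt{(v_x-\mu)^2+h^2}$. On the odd
subspace it equals $U_x/4$. Its lowest eigenvalue $\gamma_x$ is thus simple and at
distance at least $h$ from the others. Let $1-\epsilon_x$ be the expectation in
$\psi$ of the corresponding eigenprojection.

The joint ground state of the commuting operators $g_x$ is even at each site, so the
expectation of $T$ in it vanishes. The variational principle gives
\[
 \sum_x\gamma_x\geqslant E\geqslant-\|T\|+\sum_x(\gamma_x+h\epsilon_x).
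\]
Therefore $\sum_x\epsilon_x\leqslant\|T\|/h\leqslant2|\mathcal E|/h\leqslant n^2/h$.

At each site choose four even rank-one projections which diagonalize $g_x$. Their
products over $x\in A$ are the projections onto an orthonormal basis of
$\mathcal K_A$. The entropy of $\varrho_A$ is at most the Shannon entropy of its
diagonal in this basis, which in turn is at most the sum of the single-site Shannon
entropies. The one at $x$ is bounded by
\[
 -\epsilon_x\ln\epsilon_x-(1-\epsilon_x)\ln(1-\epsilon_x)+\epsilon_x\ln3
 \leqslant\big(2e^{-1}+1+\ln3\big)\sqrt{\epsilon_x}\leqslant3\sqrt{\epsilon_x}.
\]
Finally, $\sum_x\sqrt{\epsilon_x}\leqslant(n\sum_x\epsilon_x)^{1/2}\leqslant\sqrt{n^3/h}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Define
\begin{equation}\label{eq:f}
 f(\mu):=\int_0^{n^4}w(h)\sqrt{\kappa(\mu,h)}\dd h,\qquad
 w(h):=\begin{cases}n^2h^{-3/4},&h\leqslant n^{-8},\\ 3/h,&h>n^{-8}.\end{cases}
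\end{equation}
The integrals of $w$ over $(0,n^{-8}]$ and $(n^{-8},n^4]$ equal $4$ and $36\ln n$,
respectively. Minkowski's inequality and~\eqref{eq:sumrule} therefore give
\[
 \|f\|_{L^2(\R)}\leqslant\sqrt2\,(4+36\ln n)\leqslant60\ln n ,
\]
where we used $n\geqslant2$.

If $\mu$ is regular, then $S_h(A)$ converges to $S_0(A):=S(\psi_\mu,A)$ as
$h\downarrow0$. Lemma~\ref{lem:large} and~\eqref{eq:crude} show that
$\|S_{n^4}\|_\A\leqslant3\sqrt n$. We use the second bound in~\eqref{eq:derivative}
for $h\leqslant n^{-8}$ and the first for larger $h$. This gives
\[
 \|S_0\|_\A\leqslant\|S_{n^4}\|_\A+\int_0^{n^4}\|\partial_hS_h\|_\A\dd h
 \leqslant\sqrt n\,\big(3+4+f(\mu)\big),
\]
which is~\eqref{eq:graph}.
\end{proof}

\subsection{Enhanced area law on the torus}

To pass from a family of regions to a single one, we use translation invariance and
strong subadditivity,
\begin{equation}\label{eq:ssa}
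 S(A\cup A')+S(A\cap A')\leqslant S(A)+S(A'),
\end{equation}
which for lattice fermions is proven in~\cite{AM}.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
By Proposition~\ref{prop:regular} it suffices to consider regular $\mu$. We write
$S(A)=S(\psi_\mu,A)$. If $|\mu|>2d$, the unique minimizer of $T-\mu N$ is the empty or
the completely filled state. Both also minimize the interaction, so all entropies
vanish. We may thus assume $|\mu|\leqslant2d$, and we set
\[
 \lambda(\mu):=4\sqrt{d\,8^d}\,\big(7+f(\mu)\big).
\]
Since $n=L^d$, the norm of $\lambda$ in $L^2([-2d,2d])$ is at most a $d$-dependent
multiple of $\ln L$.

We first treat boxes. Let $B\neq\Lambda$ be a box with shortest side $\ell<L$. As the
ground state is unique, the entropy of a box depends only on its side lengths.
Applying~\eqref{eq:ssa} to a box and its translate by one site shows that the entropy
is a concave function of each side length on $\{0,\dots,L\}$. It vanishes when that
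length is $0$. The entropy per site is hence non-increasing in each side length, and
every cube $Q$ of side $1\leqslant r\leqslant\ell$ satisfies
\begin{equation}\label{eq:cube}
 S(Q)\geqslant r^d\,\frac{S(B)}{|B|},\qquad|\partial Q|=2d\,r^{d-1}.
\end{equation}

Let $k=\lfloor L/(\ell+1)\rfloor$, so that $k\geqslant1$ and $k\ell\geqslant L/4$. Let
$\A$ consist of the $k^d$ cubes $(\ell+1)j+\{1,\dots,\ell\}^d$ with
$j\in\{0,\dots,k-1\}^d$, together with their non-empty concentric subcubes of sides
$\ell-2,\ell-4,\dots$. No edge joins cubes with different $j$, and no edge joins a
cube to the complement of a larger concentric one. So $\A$ is separated. For each
$j$, at least $\ell/4$ of these cubes have side $r\geqslant\ell/2$.
Theorem~\ref{thm:graph} and~\eqref{eq:cube} imply
\[
 L^d\big(7+f(\mu)\big)^2
 \geqslant k^d\,\frac\ell4\,\frac{(\ell/2)^{d+1}}{2d}\left(\frac{S(B)}{|B|}\right)^2
 \geqslant\frac{L^d}{16d\,8^d}\left(\frac{\ell\,S(B)}{|B|}\right)^2 .
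\]
In other words,
\begin{equation}\label{eq:box}
 S(B)\leqslant\lambda(\mu)\,\frac{|B|}\ell .
\end{equation}
Since $|\partial B|\geqslant2|B|/\ell$, this proves~\eqref{eq:boxes}.

Now let $A\subset\Lambda$ be arbitrary. For $j=0,\dots,J:=\lceil\log_2L\rceil$,
partition $\{0,\dots,L-1\}$ into its non-empty intersections with the intervals
$[iL2^{-j},(i+1)L2^{-j})$. We call the $d$-fold products of these pieces the boxes of
level $j$. Their sides are at most $\ell_j:=\lceil L2^{-j}\rceil$. Each box of level
$j<J$ splits into at most $2^d$ boxes of level $j+1$, whose sides are at least
$\ell_j/4$. Let $A_j$ be the union of the boxes of level $j$ in which $A$ occupies
more than half of the sites. Then $A_0\in\{\emptyset,\Lambda\}$, so $S(A_0)=0$, and
$A_J=A$.

Adding a box $B$ to a disjoint set, or removing it from a set containing it, changes
the entropy by at most $S(B)$. This follows from subadditivity, applied to the set and
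to its complement. Thus
\begin{equation}\label{eq:step}
 S(A_{j+1})\leqslant S(A_j)+\sum_BS(B),
\end{equation}
where $B$ runs over the boxes of level $j+1$ in the symmetric difference of $A_j$ and
$A_{j+1}$.

Fix such a box $B$. Let $Q\supset B$ be its parent of level $j$, and let
$\partial_QA$ consist of the edges of $\partial A$ with both endpoints in $Q$. One of
the sets $A$, $A^c$ occupies at least half of $Q$, and the other at least half of
$B$. Hence $|Q\cap A|\,|Q\setminus A|\geqslant|Q||B|/4$. Join each ordered pair of
points of $Q$ by the path in $Q$ which adjusts the coordinates one after the other.
An edge lies on at most $\ell_j|Q|/2$ of these paths, and every path from $Q\cap A$ to
$Q\setminus A$ uses an edge of $\partial_QA$. It follows that
$|B|\leqslant2\ell_j|\partial_QA|$, and~\eqref{eq:box} gives
$S(B)\leqslant8\lambda(\mu)|\partial_QA|$.

The sum in~\eqref{eq:step} is therefore at most $2^{d+3}\lambda(\mu)|\partial A|$.
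Summing over $j$, we arrive at
\[
 S(A)\leqslant2^{d+3}\lceil\log_2L\rceil\,\lambda(\mu)\,|\partial A| ,
\]
which proves~\eqref{eq:sets}. The assertion about~\eqref{eq:rep} follows by Shiba's
transformation.
\end{proof}

\appendix
\section{Zero-free traces}\label{app}

This appendix proves Lemma~\ref{lem:corr}, using the notation of
Section~\ref{sec:two}. The step which adds the interaction is a special case of a
lemma of Lieb and Sokal~\cite{LS}. The passage from zeros to inequalities is the
elementary half of Br\"and\'en's criterion~\cite{Bra}. We use Hurwitz's theorem in
the following form: on a connected open set, a locally uniform limit of zero-free
holomorphic functions is zero-free or identically zero.

\begin{lemma}\label{lem:stable}
Let $Z(z,w)$ be the trace over $\F\otimes\F$ of a finite product, in any order, of
factors of the forms
\[
 e^{-\tau D}\otimes e^{-\tau D},\qquad1+u\,b_x^*b_x,\qquad1+z_ib_x,\qquad1+w_jb_x^* .
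\]
Here $\tau,u\geqslant0$ and $x\in\Lambda$ may vary from factor to factor, and each
variable $z_i$, $w_j$ occurs in one factor only. Then:
\begin{enumerate}[label=(\roman*)]
\item The polynomial $Z$ has non-negative coefficients and a positive constant term.
It does not vanish if all variables have positive real part.
\item Fix all variables other than $z_1,z_2$ at non-negative values, and write
$Z=Z_0+Z_1z_1+Z_2z_2+Z_{12}z_1z_2$. Then $Z_0Z_{12}\leqslant Z_1Z_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use induction on the number of factors $1+u\,b_x^*b_x$, and suppose first that
there are none. Rename the variables $\zeta_1,\dots,\zeta_m$ in their order of
appearance, and let $\beta$ be the sum of all $\tau$. Move the exponentials to the
left. The coefficient of $\prod_{i\in I}\zeta_i$ then takes the form
\[
 \Big(\tr_\F\,e^{-\beta D}\prod_{i\in I}\alpha_i\Big)^2,
\]
where the product is ordered and each $\alpha_i$ is a real linear combination of the
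$a_x$ and $a_x^*$, independent of $I$. Let $G$ be the real antisymmetric matrix with
$G_{ij}=\tr(e^{-\beta D}\alpha_i\alpha_j)/\tr e^{-\beta D}$ for $i<j$. By Wick's
theorem, the trace above is $\tr e^{-\beta D}$ times the Pfaffian of the principal
submatrix $G_I$, understood as zero for odd $|I|$. The square of this Pfaffian is
$\det G_I$. Summing over $I$ gives
\[
 Z=\big(\tr e^{-\beta D}\big)^2\det\big(1+\operatorname{diag}(\zeta)\,G\big).
\]
If all $\re\zeta_i>0$, the matrix $\operatorname{diag}(\zeta)^{-1}+G$ has a positive
definite Hermitian part. It is thus invertible, and $Z\neq0$.

For the induction step, replace one factor $1+u\,b_x^*b_x$, where we may assume $u>0$,
by $(1+\eta b_x^*)(1+\xi b_x)$ with two new variables. The resulting trace
\[
 F(\xi,\eta)=F_0+F_1\xi+F_2\eta+F_{12}\xi\eta
\]
satisfies (i), and $Z=F_0+uF_{12}$. In particular, $Z$ has non-negative coefficients
and a positive constant term. Let the old variables range over the product $\Omega$ of
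open right half-planes. For $\re\xi>0$,
\[
 F(\xi,u/\xi)=Z+F_1\xi+uF_2/\xi\neq0\qquad\text{on }\Omega .
\]
If $F_1\equiv0$, we let $\xi\to+\infty$, and Hurwitz's theorem shows that $Z$ is
zero-free on $\Omega$. Otherwise the same limit, taken after division by $\xi$, shows
that $F_1$ is zero-free. Both roots of $F_1\xi^2+Z\xi+uF_2$ have non-positive real
part, so $\re(Z/F_1)\geqslant0$ on $\Omega$. By the open mapping theorem, $Z/F_1$ is
zero-free or identically zero. The positive constant term of $Z$ excludes the latter.

(ii) The trace of an operator which changes the particle number vanishes. Every
monomial of $Z$ therefore has the same degree in $z$ as in $w$, and
$Z(z,w)=Z(-\mathrm iz,\mathrm iw)$. By (i), $Z\neq0$ whenever all $\im z_i>0$ and all
$\im w_j<0$. Let the variables other than $z_1,z_2$ approach their prescribed values
from these half-planes. Since $Z_0>0$, Hurwitz's theorem shows that the limit has no
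zero with $\im z_1,\im z_2>0$. If $Z_0Z_{12}>Z_1Z_2$, such a zero would be given by
\[
 z_1=\mathrm i,\qquad z_2=-\frac{Z_0+\mathrm iZ_1}{Z_2+\mathrm iZ_{12}},
 \qquad\text{since}\quad\im z_2=\frac{Z_0Z_{12}-Z_1Z_2}{Z_2^2+Z_{12}^2}>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
We may take $H$ to be the operator~\eqref{eq:two} and $\Delta_x=b_x$. For
$s\geqslant0$ and $\tau=s/m$, the Lie product formula reads
\[
 e^{-sH}=\lim_{m\to\infty}\Big[\big(e^{-\tau D}\otimes e^{-\tau D}\big)
 \prod_{x\in\Lambda}(1+\tau U_xb_x^*b_x)(1+\tau hb_x)(1+\tau hb_x^*)\Big]^m .
\]
For $\beta>t$, the polynomial
$\tr\big[e^{-(\beta-t)H}(1+z_1b_x)e^{-tH}(1+z_2b_y)\big]$ is hence a limit of
polynomials covered by Lemma~\ref{lem:stable}(ii). Its coefficients are real and
satisfy
\[
 \tr\big[e^{-\beta H}\big]\,\tr\big[e^{-(\beta-t)H}b_xe^{-tH}b_y\big]
 \leqslant\tr\big[e^{-\beta H}b_x\big]\,\tr\big[e^{-\beta H}b_y\big].
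\]
We divide by $(\tr e^{-\beta H})^2$ and let $\beta\to\infty$. The ground state is
unique by Lemma~\ref{lem:unique}, so the limit is~\eqref{eq:corr}.
\end{proof}

\end{document}
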